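\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\KK}{\mathbb K}
\newcommand{\bq}{\mathbf q}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
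\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\title[A product formula for parabolic $G$-bundles]{A product formula for parabolic principal $G$-bundles with nilpotent sections over a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fix a split connected reductive group $G$ over a finite field of large characteristic, and a nilpotent orbit of $G$. We prove a product formula for the count of parabolic $G$-bundles with a nilpotent section of this generic type, over any curve and with any number of marked points. Its local factors are deformed nilpotent orbital integrals. We show that they span the same space as the characters of finitely many multigraded representations of the Weyl group, which come from simple modules over a Coulomb branch algebra. If the orbit has a single form over local fields, the local factor is a graded character of the regular representation. For $GL_N$ it specializes to the modified Macdonald polynomial, and we recover Macdonald positivity.
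\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Schiffmann \cite{Sch} and Mozgovoy--Schiffmann \cite{MS} counted stable Higgs bundles over a curve $X/\mathbb F_q$ by first counting vector bundles with a nilpotent endomorphism. Mellit \cite{Mel} treated the parabolic case by means of a factorization theorem. Once the generic Jordan type of the endomorphism is fixed, each marked point multiplies the generating function by a factor that is independent of the curve and of the other points. He identified this factor with a modified Macdonald polynomial through a computation on $\mathbb P^1$ with two marked points. By Haiman's theorem \cite{Hai}, it is therefore a bigraded character of the regular representation of the symmetric group.

Singh \cite{Sin} carried out the two-point computation on $\mathbb P^1$ for every split reductive group $G$, and pointed out that a product formula is needed to go further. Jakob and Yun \cite{JY} have since related the count of absolutely indecomposable $G$-bundles to parabolic $G$-Higgs bundles. As far as we know, no analogue of Mellit's theorem for general $G$ has been published.

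We prove one here, for every nilpotent orbit, every curve and any number of marked points (Theorem \ref{global}). Its substance is the description of the local factors (Theorem \ref{local}). A nilpotent orbit may have several forms over a local field. Each form has its own factor, and this factor need not be a polynomial. Nevertheless the span of the factors is also spanned by characters of graded subrepresentations of the regular representation of the Weyl group $W$. When there is a single form, the theorems of Mellit and Haiman both carry over: there is one factor, and it is a graded character of the regular representation of $W$ (Corollary \ref{single}). For $GL_N$ we obtain another proof of Macdonald positivity; for earlier ones see \cite{Hai,GH,Gor,BF}. Our polynomials are indexed by nilpotent orbits and involve several variables $t_i$. They differ from the Macdonald polynomials of root systems, and we do not compare them with the bigraded objects attached to commuting varieties in \cite{Gin,GKO,Kiv}.

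The proof has three steps. We first attach a graded category to the orbit. It is a version of Webster's extended category \cite{Web} for a Coulomb branch \cite{BFN}, and is glued from Ext algebras of Lusztig's sheaves on graded Lie algebras \cite{Lus}, described as in \cite{VV,Sau}. Next we show that the character of any finite-dimensional module is a combination of orbital integrals. For this we adapt the descent method of Waldspurger \cite{Wal} and DeBacker \cite{DeB} (see also \cite{LY}) to the deformed integrals. Finally we obtain the converse from a variant of the geometric modules of \cite{HKW,GK}.

We do not carry out the passage from nilpotent sections to stable $G$-Higgs bundles, so their Betti numbers are not computed here. That passage requires a truncation of the non-elliptic terms of Section \ref{product}, and an evaluation of the counts without parabolic structure.

\section{Preliminaries}
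\begin{convention}
Let $k=\mathbb F_q$, $F=k((z))$ and $\cO=k[[z]]$. Let $G$ be a split connected reductive $k$-group with split maximal torus $T$, simple roots $\Pi$ and Weyl group $W$. The characteristic $p$ exceeds a bound depending on the root datum and on the grading $\eta$ below. In particular, Jacobson--Morozov theory applies, stabilizers are smooth, and the component groups and splitting extensions that occur have order prime to $p$. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.
\end{convention}

\subsection{Adapted gradings}\label{gradings}
An element $\eta\in X_*(T)\otimes\mathbb Q$ defines a grading $\g=\bigoplus\g_j$ and a parabolic subgroup $Q=LU$, with $\mathfrak l=\g_0$ and $\mathfrak u=\g_{>0}$. Put $V=\g_2$.

\begin{definition}
The grading $\eta$ is \emph{adapted} to $e\in V(k)$ if $Z_G(e)\subset Q$ and the group $H:=Z_L(e)$ is reductive (possibly disconnected).
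\end{definition}

Every nilpotent element has a conjugate to which a Dynkin grading is adapted. Other gradings are needed only in Section \ref{gln}. We fix $e$ and an adapted $\eta$ for the rest of the paper.

Since $\ad e$ is injective on $\g_{<0}$, duality gives $[\g_j,e]=\g_{j+2}$ for $j>-2$. Hence $V^\circ:=L\cdot e$ is open in $V$, we have $U\cdot v=v+\g_{>2}$ for $v\in V^\circ$, and
\begin{equation}\label{orbit}
G\cdot e=G\times^Q(V^\circ+\g_{>2}).
\end{equation}
As $V^\circ$ is affine, its complement is a hypersurface $f_1\cdots f_m=0$. Here the $f_i$ are irreducible and $f_i(gv)=\nu_i(g)f_i(v)$ for characters $\nu_i$ of $L$. Every character of $H_{\bar k}$ extends to $L$, because equivariant line bundles on $V^\circ$ extend to $V$.

A character of $L$ that is trivial on $H$ defines a unit on $V^\circ$, so it is a monomial in the $\nu_i$. This applies to a power of $\det_V$, since $V\cong\mathfrak l/\mathfrak h$ as an $H$-module. It also applies to the determinant of $\bigoplus_{0<j<2}\g_j$, since $H$ preserves the symplectic form $\langle e,[\cdot,\cdot]\rangle$ on the dual space. We write the latter determinant as $\prod\nu_i^{a_i}$.

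\subsection{Springer functions}
The direct image of the constant sheaf under the Grothendieck resolution of $\g$ decomposes as $\mathcal S=\bigoplus_{\chi\in\Irr W}\chi\otimes\mathcal S_\chi$, with $\mathcal S_1$ constant. Let $\sigma_\chi:\g(k)\to\mathbb C$ be the trace function of $\mathcal S_\chi$, and put $\sigma=\sum\sigma_\chi\,\chi$. For a formal sum $f=\sum f_\chi\,\chi$ and $J\subset\Pi$, write
\[
f[J]=\sum_\chi f_\chi\dim\chi^{W_J}.
\]
The number of rational parabolic subalgebras of type $J$ containing $\theta\in\g(k)$ is $\sigma(\theta)[J]$ (see \cite{BM}).

\subsection{Local factors}
A \emph{form} of $e$ is a $G(F)$-orbit $\xi$ in $(G\cdot e)(F)$. By \eqref{orbit}, the map $\xi\mapsto\xi\cap V(F)$ identifies forms with $L(F)$-orbits in $V^\circ(F)$. These orbits are open and finite in number. Any $\theta\in\xi$ is $G(\cO)$-conjugate to an element of $w+\g_{>2}(F)$ with $w\in V^\circ(F)$, and
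\[
d(\theta)=d(w):=(\val f_1(w),\dots,\val f_m(w))\in\mathbb Z^m
\]
is well defined. Let $\KK$ be the fraction field of $\mathbb C[[t_1,\dots,t_m]]$. Using an invariant measure on $\xi$, define the \emph{local factor}
\begin{equation}\label{factor}
\Theta_\xi=\frac{\int_{\xi\cap\g(\cO)}\sigma(\theta\bmod z)\,t^{d(\theta)}\,d\theta}{\int_{\xi\cap\g(\cO)}t^{d(\theta)}\,d\theta}\in\KK[\Irr W].
\end{equation}
By \eqref{orbit}, the invariant measure is the $G(\cO)$-average of $\prod|f_i|^{a_i}$ times Haar measure on $\g_{\geq2}(F)$, as in \cite{RR}. Put $u_i=q^{-a_i}t_i$. Up to a constant, the numerator of \eqref{factor} is then
\begin{equation}\label{rao}
\int_{\xi\cap V(\cO)}\ \sum_{v'\in\g_{>2}(k)}\sigma(\bar w+v')\,u^{d(w)}\,dw,
\end{equation}
and the denominator is the coefficient of the trivial character in it.

\section{Main Results}
\subsection{Positivity of local factors}
Let $\bq$ be an indeterminate.

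\begin{theorem}\label{local}
There are finitely many elements
\[
\widetilde H_1,\dots,\widetilde H_r\in\mathbb Z_{\geq0}[\bq^{\pm1},t_1^{\pm1},\dots,t_m^{\pm1}][\Irr W],
\]
depending only on the root datum and on $\eta$, with the following properties.
\begin{enumerate}[(i)]
\item Each $\widetilde H_j$ is the character of a $\mathbb Z^{1+m}$-graded representation of $W$ that contains every $\chi$ at most $\dim\chi$ times.
\item At $\bq=q$, the $\KK$-span of the $\widetilde H_j$ equals the $\KK$-span of the local factors $\Theta_\xi$ of all forms of $e$.
\end{enumerate}
\end{theorem}

The $\widetilde H_j$ are defined in \eqref{defH}, in terms of the simple modules over an explicit category.

We say that $e$ \emph{has a single form} if $H$ is connected and $e$ has only one form over $k'((z))$ for every finite extension $k'/k$. This holds whenever $H$ is connected with simply connected derived group. Indeed, the torus $H/[H,H]$ is then split by Section \ref{gradings}, so $H^1(k'((z)),H)$ is trivial by \cite{BT}. In particular it holds for all nilpotent elements of $\mathfrak{gl}_N$.

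\begin{corollary}\label{single}
If $e$ has a single form $\xi$, then $\Theta_\xi=\widetilde H_e(q,t)$ for an element
\[
\widetilde H_e\in\mathbb Z_{\geq0}[\bq^{\pm1},t_1,\dots,t_m][\Irr W]
\]
that does not depend on $k$. It satisfies $\widetilde H_e(q,0)=\sigma(e)$, and $\widetilde H_e(1,1)$ is the regular character of $W$.
\end{corollary}

Both statements are proved in Section \ref{modules}.

\subsection{The product formula}\label{product}
Let $X$ be a smooth projective geometrically connected curve over $k$, with function field $K$. Fix a line bundle $\mathcal L$ and distinct points $x_1,\dots,x_n\in X(k)$. At these points fix local coordinates and trivializations of $\mathcal L$.

A \emph{pair of type $e$} consists of a principal $G$-bundle $\cE$ and a section $\Psi$ of $\ad(\cE)\otimes\mathcal L$ whose generic value is geometrically conjugate to $e$. It determines a form of $e$ at each $x_i$. By \eqref{orbit} it also determines a reduction of $\cE$ to $Q$, whose degree we denote by
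\[
\delta(\Psi)\in\Lambda:=\operatorname{Hom}(X^*(L),\mathbb Z).
\]
The $f_i(\Psi)$ are nonzero sections of line bundles. Let $d(\Psi)\in\mathbb Z_{\geq0}^m$ record the degrees of their divisors.

Two normalizations make the count finite. First, let $\Lambda_0\subset\Lambda$ be the image of the cocharacter lattice of the maximal split central torus of $H$. The vector $d(\Psi)$ does not detect shifts of $\delta(\Psi)$ by $\Lambda_0$, so we fix a set $D$ of representatives of $\Lambda/\Lambda_0$.

Second, let $Z$ be the automorphism group of the generic fibre of a pair. Call the pair \emph{elliptic} if the characters of $L$ span, over $\mathbb Q$, the $K$-rational characters of $Z^\circ$. All pairs are elliptic if $H$ is connected or $H^\circ$ is semisimple. We will see that the non-elliptic pairs of a given degree have infinite volume as soon as there is one, so they must be left out.

For $J_1,\dots,J_n\subset\Pi$, put
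\[
\Omega_e(J_1,\dots,J_n)=\sum\frac{t^{d(\Psi)}}{|\Aut(\cE,\Psi,\mathfrak p_1,\dots,\mathfrak p_n)|}.
\]
The sum runs over isomorphism classes of elliptic pairs of type $e$ with $\delta(\Psi)\in D$, equipped with parabolic structures $\mathfrak p_i\ni\Psi(x_i)$ of types $J_i$. Let $\Omega_e$ be the same sum without parabolic structures. Let $\Omega_e^{\xi_1,\dots,\xi_n}$ be the part of $\Omega_e$ in which the form at $x_i$ is $\xi_i$. Using Theorem \ref{local}, choose $b_{\xi,j}\in\KK$ with $\Theta_\xi=\sum_jb_{\xi,j}\widetilde H_j(q,t)$.

\begin{theorem}\label{global}
These sums belong to $\mathbb Q[[t_1,\dots,t_m]]$, and
\[
\Omega_e(J_1,\dots,J_n)=\sum_{j_1,\dots,j_n}\Big(\sum_{\xi_1,\dots,\xi_n}\Omega_e^{\xi_1,\dots,\xi_n}\prod_{i=1}^n b_{\xi_i,j_i}\Big)\prod_{i=1}^n\widetilde H_{j_i}(q,t)[J_i].
\]
If $e$ has a single form, then
\[
\Omega_e(J_1,\dots,J_n)=\Omega_e\cdot\prod_{i=1}^n\widetilde H_e(q,t)[J_i].
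\]
\end{theorem}

The proof is in Section \ref{counting}.

\begin{example}
Let $G$ be simple and adjoint, and use Dynkin gradings. The following formulas come directly from \eqref{rao}.
\begin{enumerate}[(i)]
\item For regular $e$ the variables are indexed by $\Pi$, and
\[
\widetilde H_e[J]=\sum_w\prod_{\alpha\in\Pi,\ w^{-1}\alpha<0}t_\alpha,
\]
where $w$ runs over the minimal representatives of $W/W_J$.
\item For minimal $e$ we get $\widetilde H_e=\sigma(e)+q^{1-h^\vee}t\,(\sigma(0)-\sigma(e))$, where $h^\vee$ is the dual Coxeter number.
\item Let $e$ be subregular in $G=SO_5$. Then $V$ is the space of binary quadratic forms, and $e$ has four forms, classified by the discriminant. Let $\epsilon_1$ be the linear character in $H^2$ of the Springer fibre of $e$, and put
\[
\epsilon_2=\epsilon_1\cdot\mathrm{sgn},\qquad \Sigma=1+(q+t^2)\,\mathrm{refl}+qt^2\,\mathrm{sgn}.
\]
The split form has factor $\Sigma+q\epsilon_1+t^2\epsilon_2$. The two ramified forms have factor $\Sigma+q^{-1}t^2\epsilon_1+q^2\epsilon_2$. For the remaining form, one subtracts from the last expression
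\[
\frac{(1-q^{-2}t^2)(1-q^{-3}t^2)}{1+q^{-3}t^2}\,(q\epsilon_1+q^2\epsilon_2).
\]
So Corollary \ref{single} fails without its hypothesis. The span in Theorem \ref{local} has basis $\Sigma,\epsilon_1,\epsilon_2$.
\end{enumerate}
\end{example}

\section{Flag sheaves and the category $\cR$}
\subsection{The apartment}
Put $\fa=X_*(T)\otimes\mathbb R$. Facets and alcoves in $\fa$ are taken with respect to the affine root hyperplanes of $G$. For $x\in\fa$, let $V(x)\subset V(F)$ be the $\cO$-span of the $z^j\g_\alpha$ with $\g_\alpha\subset V$ and $\alpha(x)+j\geq0$. Define $V(x+)$ by the strict inequality. We identify
\[
V_x:=V(x)/V(x+)=\bigoplus_{\alpha(\eta)=2,\ \alpha(x)\in\mathbb Z}\g_\alpha\subset V.
\]
Likewise, the reductive quotient of the parahoric subgroup $L(x)\subset L(F)$ is a connected subgroup $L_x\subset L$. Since $V_x$ is a graded piece of a reductive Lie algebra, $L_x$ has finitely many orbits on it.

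The group $\Gamma=N_L(T)(F)/T(\cO)=X_*(T)\rtimes W_L$ acts on $\fa$, with finitely many orbits on alcoves. It contains the Weyl group $W_x$ of $L_x$. For $g\in L(F)$, put
\[
\deg g=(\val\nu_i(g))_i,\qquad \omega(g)=\bq^{-\val\det_V(g)}u^{\deg g}.
\]

Write $y\succeq x$ if $x$ lies in the closure of the facet of $y$. In this case $y-x$ grades $V_x$, with $V_x^0=V_y$. The images of $V(y)$ and $V(y+)$ in $V_x$ are $V_x^{\geq0}$ and $V_x^{>0}$. The image of $L(y)$ in $L_x$ is a parabolic subgroup $L_yU_{x,y}$. For a function $\phi$ on $V_x(k)$, define
\[
(\res\phi)(v)=\sum_{v'\in V_x^{>0}(k)}\phi(v+v'),\qquad v\in V_y(k).
\]

\subsection{Definition of $\cR$}
Let $A$ be the symmetric algebra of $X^*(T)\otimes\mathbb C$, on which $\Gamma$ acts through $W_L$. Put $\mathbb D=\Frac(A)\rtimes\Gamma$. Let $C,C'$ be adjacent alcoves. Let $a$ be the affine root that vanishes on their common wall and is positive on $C$, and let $\alpha$ be its gradient. Define
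\[
\tau_{C,C'}=\begin{cases}\alpha^{-1}(1-s_a)&\text{if }\alpha(\eta)=0,\\ \alpha&\text{if }\alpha(\eta)=-2,\\ 1&\text{otherwise.}\end{cases}
\]

\begin{definition}
The objects of the linear category $\cR$ are the alcoves. Its morphisms lie in $\mathbb D$ and are generated by $A\subset\cR(C,C)$, by $\gamma\in\cR(C,\gamma C)$ for $\gamma\in\Gamma$, and by $\tau_{C,C'}\in\cR(C,C')$. The subcategory $\cR_x$ has objects $C\succeq x$, and is generated by $A$, $W_x$ and the $\tau_{C,C'}$ between these objects.
\end{definition}

We grade $\cR$ by the group of monomials in $\bq,u_1,\dots,u_m$: linear forms have degree $\bq$, and $\gamma$ has degree $\omega(\gamma)$. A \emph{module} is a graded linear functor $C\mapsto M_C$ to graded vector spaces. It is \emph{finite} if all $M_C$ are finite-dimensional. Graded dimension is denoted by $\ch$.

For any two alcoves $C,C''$, let $\tau_{C,C''}$ be the product of the $\tau$'s along a chosen minimal gallery. Put
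\[
b_\gamma=\gamma\,\tau_{C,\gamma^{-1}C'}\in\cR(C,C').
\]

\begin{lemma}\label{triangular}
We have $\tau_{C,C''}=c+\sum_{\gamma\neq1}c_\gamma\gamma$ with coefficients in $\Frac(A)$. Here $c\neq0$ is independent of the gallery, and $c_\gamma=0$ unless $\gamma^{-1}C''$ is strictly closer to $C$ than $C''$ is. Consequently the $b_\gamma$ are linearly independent over $A$.
\end{lemma}
\begin{proof}
Expand the product. The term using no reflection is a product over the hyperplanes that separate $C$ from $C''$. If a term uses reflections at certain steps, fold the gallery at those steps, beginning with the last. This gives a shorter gallery from $C$ to $\gamma^{-1}C''$.
\end{proof}

\subsection{Flag sheaves}
For an alcove $C\succeq x$, let $B_C\subset L_x$ and $V^C\subset V_x$ be the images of $L(C)$ and $V(C)$. Let $S_C$ be the direct image of the constant sheaf under the proper map
\[
\widetilde V_C=L_x\times^{B_C}V^C\longrightarrow V_x.
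\]
Its equivariant cohomology is $A$. All Ext groups are $L_x$-equivariant and taken over $\bar k$.

\begin{lemma}\label{ext}
The odd Ext groups between the $S_C$ vanish. The action on $A$ gives an isomorphism
\[
\bigoplus_i\Ext^{2i}(S_C,S_{C'})(i)\cong\cR_x(C,C')=\bigoplus_{\gamma\in W_x}Ab_\gamma,
\]
and Frobenius acts trivially on the left side.
\end{lemma}
\begin{proof}
Each generator of $\cR_x$ is induced by a morphism defined over $k$. For $A$ we use Chern classes, and for $W_x$ transport of structure. Up to sign, the three cases of $\tau$ are pull-push through a minimal parabolic, a Gysin map, and a restriction (or the identity). The algebra $\Frac(A)\rtimes W_x$ acts faithfully on $\Frac(A)$. So the resulting lifts of the $b_\gamma$ are $A$-linearly independent by Lemma \ref{triangular}.

The Ext group is the equivariant Borel--Moore homology of $\widetilde V_C\times_{V_x}\widetilde V_{C'}$. Stratify this space by relative position $\gamma\in W_x$, and put $C''=\gamma^{-1}C'$. The stratum is $L_x\times^{B_C\cap B_{C''}}(V^C\cap V^{C''})$. It contributes a free $A$-module with one generator, in degree $2j$, where
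\[
j=\dim V^{C''}/(V^C\cap V^{C''})-\dim B_C/(B_C\cap B_{C''}).
\]
Thus there is no odd part. Since $b_\gamma$ has degree $\bq^j$, a comparison of Hilbert series shows that the lifts form a basis.
\end{proof}

Write $\langle i\rangle=[-2i](-i)$. Let $\cQ_x$ be the category of direct summands of finite sums of the $S_C\langle i\rangle$. By Lemma \ref{ext}, its objects are given by idempotent matrices over $\cR_x$, and they carry Weil structures respected by all morphisms. Hence each $S\in\cQ_x$ has a trace function $\phi_S$ on $V_x(k)$. Let $\cF_x$ be the complex span of these functions.

A module $M$ extends to an additive functor $S\mapsto M(S)$ on $\cQ_x$, and $\langle i\rangle$ multiplies degrees by $\bq^i$. For $y\succeq x$, parabolic induction $\Ind:\cQ_y\to\cQ_x$ preserves the flag sheaves and the geometric generators above. So it corresponds to the inclusion $\cR_y\subset\cR_x$, and $M(\Ind S)=M(S)$.

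\begin{lemma}\label{functions}
\begin{enumerate}[(i)]
\item The trace functions of the indecomposable objects of $\cQ_x$, taken up to the shifts $\langle i\rangle$, are linearly independent.
\item If $y\succeq x$, then $\res\cF_x\subset\cF_y$.
\item For $\chi\in\Irr W$ there is an object $S_\chi\in\cQ_0$ with
\[
\phi_{S_\chi}(v)=\sum_{v'\in\g_{>2}(k)}\sigma_\chi(v+v').
\]
Its stalk at $0$ and the space $H_c^*(V_{\bar k},S_\chi)$ both have total dimension $\dim\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By the decomposition theorem, the indecomposable objects are shifted intersection complexes of irreducible equivariant local systems on orbits. No two differ by an odd shift, by Lemma \ref{ext}. On a given orbit, the trace functions of distinct such local systems are independent by orthogonality of twisted characters. Induction on the closure order gives the claim.

(ii) Let $r$ denote restriction to $V_x^{\geq0}$ followed by the compactly supported direct image to $V_y$. Stratify the flag variety of $L_x$ by the orbits of $L_yU_{x,y}$. Over each orbit, the preimage of $V_x^{\geq0}$ in $\widetilde V_C$ is an iterated affine bundle over one of the spaces $\widetilde V_{C'}$ attached to $y$. So if $S$ is a sum of shifted flag sheaves, then $rS$ is an iterated extension of objects $S_{C'}\langle i\rangle$. The extension splits over $\bar k$ by Lemma \ref{ext}.

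The Weil structure of $rS$ differs from that of the direct sum by a unipotent automorphism, which commutes with the latter structure. For an idempotent $\epsilon$ of $S$, the idempotent $r\epsilon$ commutes with both structures. They therefore give the same trace function on its image. This proves (ii).

(iii) Apply the same argument to $\mathcal S$, using $\g\supset\g_{\geq2}\to V$ and the $Q$-orbits on the flag variety of $G$. Put $S_\chi=r\mathcal S_\chi$. The two spaces in question are $H_c^*(\g_{>2},\mathcal S_\chi)$ and $H_c^*(\g_{\geq2},\mathcal S_\chi)$. They are even, since $S_\chi\in\cQ_0$. By equivariance under scaling, their Euler characteristics equal that of the stalk of $\mathcal S_\chi$ at $0$. This is $\dim\chi$, because the cohomology of the flag variety is the regular representation.
\end{proof}

The construction of $S_\chi$ spreads out over a localization of $\mathbb Z$. By generic base change, for large $p$ the corresponding idempotent matrices over $\cR_0$ may be taken independent of $k$. The $\nu_i$ and $a_i$ are independent of $k$ as well.

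\subsection{Modules over $\cR$}
\begin{proposition}\label{gluing}
Suppose that graded spaces $M_C$ are given, with an operator of the correct degree for each generator of $\cR$. Assume that
\begin{enumerate}[(a)]
\item the relations of every $\cR_x$ hold;
\item the operators $\gamma$ form an action of $\Gamma$, and conjugation by $\gamma$ takes $f\in A$ to $\gamma(f)$ and $\tau_{C,C'}$ to $\tau_{\gamma C,\gamma C'}$.
\end{enumerate}
Then $M$ is an $\cR$-module.
\end{proposition}
\begin{proof}
The $b_\gamma$ are independent in $\cR$. So it suffices to reduce every word in the generators to an $A$-combination of the $b_\gamma$, using only (a) and (b). We induct on the number of letters $\tau$.

By (b), elements of $\Gamma$ can be moved to the left. So can elements of $A$, modulo words with fewer letters $\tau$, because $\tau f-f\tau$ is zero or lies in $As_a$. We are left with the product along a gallery.

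Consider the two minimal galleries between opposite alcoves around a facet of codimension two. By Lemmas \ref{triangular} and \ref{ext}, their products differ by a combination of $b_\gamma$ with $\gamma\neq1$, and these have fewer letters $\tau$. Thus braid moves are allowed. By Tits's solution of the word problem, braid moves turn any gallery either into the chosen minimal one or into a gallery containing consecutive alcoves $C,C',C$. In the second case we use $\tau_{C',C}\tau_{C,C'}\in A$.
\end{proof}

\begin{lemma}\label{simple}
Let $M$ be a simple graded module with finite-dimensional homogeneous components. Suppose that $M$ is not isomorphic to a nontrivial shift of itself. Then $M$ is finite and $\dim M(S_\chi)\leq\dim\chi$. Up to multiplication by monomials, such modules give only finitely many functions $S\mapsto\ch M(S)$.
\end{lemma}
\begin{proof}
Choose representatives $C_1,\dots,C_s$ of the $\Gamma$-orbits of alcoves. Modules are the same as graded modules over $\mathbf R=\bigoplus\cR(C_i,C_j)$. This algebra has finitely many homogeneous generators. Let $E$ be the fraction field of $A[X_*(T)]$. The algebra $\mathbb D$ acts faithfully on $E$ by $E^{W_L}$-linear maps. So $\mathbf R$ embeds in the algebra of matrices of size $s|W_L|$ over the field $E^{W_L}$.

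By hypothesis, the only homogeneous endomorphisms of $M$ are scalars. The graded density theorem shows that $\mathbf R$ acts densely on $\bigoplus M_{C_i}$. By the Amitsur--Levitzki theorem, this space has dimension at most $s|W_L|$. It is spanned by applying words of bounded length in the generators to a single homogeneous vector. Hence its degrees lie in a translate of a fixed finite set. This gives the last assertion, since each indecomposable $S$ is a summand of a shifted flag sheaf, and there are finitely many of them up to shifts and $\Gamma$.

Let $\epsilon$ be the idempotent matrix defining $S_\chi$. The corner algebra cut out by $\epsilon$ from matrices over $\cR$ acts faithfully on the image of $\epsilon$ in a sum of copies of $E$. Since $E=A\otimes_{A^{W_L}}E^{W_L}$, this image is
\[
H_L^*(V_{\bar k},S_\chi)\otimes_{A^{W_L}}E^{W_L}.
\]
Contracting $V$ to $0$ and using Lemma \ref{functions}(iii), we see that it has dimension $\dim\chi$ over $E^{W_L}$. By density the corner algebra surjects onto $\operatorname{End}M(S_\chi)$. The Amitsur--Levitzki theorem now gives the bound.
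\end{proof}

Every finite simple module $M$ satisfies the hypotheses of the lemma. We attach to it the element
\begin{equation}\label{defH}
\widetilde H_M=\sum_\chi\ch M(S_\chi)\,\chi,\qquad\text{with }u_i=\bq^{-a_i}t_i.
\end{equation}
Let $\widetilde H_1,\dots,\widetilde H_r$ represent the nonzero $\widetilde H_M$ up to monomials. Then Theorem \ref{local}(i) holds by Lemma \ref{simple}.

\section{A homogeneity theorem}
From now on, $\omega$ and $\ch$ are evaluated at $\bq=q$.

\begin{definition}
A \emph{compatible system} is a family of $L_x(k)$-invariant functions $c_x:V_x(k)\to\KK$, for $x\in\fa$, such that
\begin{enumerate}[(a)]
\item $\res c_x=c_y$ whenever $y\succeq x$;
\item $c_{gx}(gv)=\omega(g)c_x(v)$ for $g\in N_L(T)(F)$.
\end{enumerate}
\end{definition}

Each form $\xi$ gives a compatible system $c^\xi$. Viewing $v\in V_x(k)$ as a coset of $V(x+)$, we put
\[
c_x^\xi(v)=\int_{\xi\cap v}u^{d(w)}\,dw.
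\]

\begin{theorem}\label{homogeneity}
Every compatible system is a $\KK$-linear combination of the $c^\xi$.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{conjugate}
Let $y\succeq x$, $v\in V_y(k)$ and $v'\in v+V_x^{>0}(k)$. If $\dim Lv'\leq\dim Lv$, then $v'\in U_{x,y}(k)v$.
\end{lemma}
\begin{proof}
Choose $\lambda\in X_*(T)$ having the same sign as $y-x$ on every root. Since $v=\lim_{s\to0}\lambda(s)v'$, the hypothesis gives $Lv'=Lv$. Let $\mathfrak s$ be a $\lambda$-stable complement to $[\mathfrak u_{x,y},v]$ in $V_x^{>0}$. Conjugating by elements of $U_{x,y}(k)$ of increasing weight, we may assume that $v'-v\in\mathfrak s$.

Suppose that $v'\neq v$. The curve $s\mapsto\lambda(s)v'$ lies in the smooth variety $Lv$, and so does its limit $v$. Hence the lowest weight component of $v'-v$ lies in the tangent space $[\mathfrak l,v]$. Now $v$ has degree zero for the grading of $\g$ by $(\alpha(x)\bmod\mathbb Z,\ \alpha(\lambda))$. So this component lies in $[\mathfrak u_{x,y},v]$, contradicting the choice of $\mathfrak s$.
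\end{proof}

\begin{lemma}\label{direction}
Let $v\in V_x(k)$ lie outside $V^\circ$. After conjugating $v$ by $L_x(k)$, there is $\lambda\in X_*(T)$ that fixes $v$ and satisfies $\deg z^\lambda\neq0$.
\end{lemma}
\begin{proof}
The graded Jacobson--Morozov theorem gives a $k$-cocharacter $h$ of $L_x$ for which $v$ has weight $2$. Its weights are nonnegative on the kernel of $\ad v$ and nonpositive on the cokernel. We conjugate $h$ into $T$. Then $\eta-h$ fixes $v$ and acts on the exact sequence
\[
0\to\mathfrak l_v\to\mathfrak l\to V\to V/[\mathfrak l,v]\to0.
\]
Its weights are at most $0$ on $\mathfrak l_v$ and at least $2$ on the last term, which is nonzero. Its trace on $\mathfrak l$ is zero. So its trace on $V$ is positive. A power of $\det_V$ is a monomial in the $\nu_i$, hence some $\nu_i$ is nonzero on $\eta-h$. Take for $\lambda$ a nonzero integral multiple of $\eta-h$.
\end{proof}

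\begin{proof}[Proof of Theorem \ref{homogeneity}]
\emph{Step 1: we may assume that every $c_x$ vanishes on $V^\circ$.}
If $g\in L(F)$ and both $x$ and $gx$ lie in $\fa$, then $g\in N_L(T)(F)L(x)$. So $c$ extends uniquely to the enlarged building of $L$, in such a way that (b) holds for all $g\in L(F)$. For $w\in V(x)$ with image $\bar w\in V_x$, put
\[
\rho_x(w)=c_x(\bar w)/\vol V(x+).
\]
Then $\rho_{gx}(gw)=u^{\deg g}\rho_x(w)$.

The map $\nu=(\nu_i):\fa\to\mathbb R^m$ extends to the building, with $\nu(gx)=\nu(x)-\deg g$. Say that $w$ is \emph{generic at $x$} if $w\in V(x)$ and $d(w)=-\nu(x)$. For $x\in\fa$ and $w\in V(x)$, this means exactly that $\bar w\in V^\circ$.

We claim that $\rho_x(w)$ is the same for all points $x$ at which $w$ is generic. By equivariance, we may assume that two given such points lie in $\fa$. By convexity, $w$ is generic along the segment joining them. It is therefore enough to compare points $y\succeq x$ of this segment. The image of $w+V(y+)$ in $V_x$ is $v+V_x^{>0}$, with $v\in V_y\cap V^\circ$. By Lemma \ref{conjugate}, $c_x$ is constant on this set. So (a) gives $\rho_y(w)=\rho_x(w)$, which proves the claim.

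By equivariance, there are now constants $\kappa_\xi\in\KK$ such that $\rho_x(w)=\kappa_\xi u^{d(w)}$ whenever $w\in\xi$ is generic at $x$. Integrating over a coset of $V(x+)$ that consists of generic elements, we find that $c$ and $\sum\kappa_\xi c^\xi$ agree on $V^\circ$. We subtract the latter system from $c$.

\emph{Step 2: such a system is zero.}
Otherwise, choose $x$ and $v$ with $c_x(v)\neq0$ and with $\dim Lv$ as large as possible. Take $\lambda$ as in Lemma \ref{direction}. Then $v\in V_y$ for every point $y$ of the line $x+\mathbb R\lambda$.

Let $y'\succeq y$ be points of this line. By maximality and Lemma \ref{conjugate}, each term of the sum $c_{y'}(v)=(\res c_y)(v)$ equals either $0$ or $c_y(v)$, and one term is $c_y(v)$ itself. So $c_{y'}(v)$ is a positive integer multiple of $c_y(v)$. It follows that $c_{x-\lambda}(v)/c_x(v)\in\mathbb Q_{>0}$. But $z^\lambda$ takes $(x,v)$ to $(x-\lambda,v)$, so by (b) this ratio is $\omega(z^\lambda)$. This is a nonconstant monomial in $u$, a contradiction.
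\end{proof}

\section{Characters and orbital integrals}\label{modules}
Normalize Haar measures so that $V(\cO)$ and the pro-unipotent radical of an Iwahori subgroup of $L(F)$ have volume one. For $S\in\cQ_x$ and an invariant function $c_x$ on $V_x(k)$, put
\[
\langle c_x,S\rangle=\frac1{\vol L(x)}\sum_{v\in V_x(k)}c_x(v)\phi_S(v).
\]
For $y\succeq x$ and $S\in\cQ_y$, the definition of induction gives
\begin{equation}\label{adjoint}
\langle c_x,\Ind S\rangle=\langle\res c_x,S\rangle.
\end{equation}
By \eqref{rao} and Lemma \ref{functions}(iii),
\begin{equation}\label{theta}
\Theta_\xi=\sum_\chi\frac{\langle c_0^\xi,S_\chi\rangle}{\langle c_0^\xi,S_1\rangle}\,\chi.
\end{equation}

\subsection{Characters are combinations of orbital integrals}
\begin{proposition}\label{first}
For every finite module $M$, the function $S\mapsto\ch M(S)$ is a $\KK$-linear combination of the functions $S\mapsto\langle c_x^\xi,S\rangle$.
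\end{proposition}
\begin{proof}
By Lemma \ref{functions}(i), the rule $\phi_S\mapsto\ch M(S)$ defines a linear map $\cF_x\to\KK$. The standard Hermitian form on $\cF_x$ is positive definite. So there is a unique $c_x\in\overline{\cF_x}\otimes\KK$ with $\langle c_x,S\rangle=\ch M(S)$ for all $S\in\cQ_x$.

Let $y\succeq x$. Then $\res c_x\in\overline{\cF_y}\otimes\KK$ by Lemma \ref{functions}(ii). By \eqref{adjoint} and the equality $M(\Ind S)=M(S)$, it has the defining property of $c_y$. Hence $\res c_x=c_y$.

Transport by $g\in N_L(T)(F)$ identifies $\cQ_x$ with $\cQ_{gx}$, and corresponds to conjugation by the image of $g$ in $\Gamma$. Thus $\ch M(gS)=\omega(g)\ch M(S)$, and uniqueness gives $c_{gx}(gv)=\omega(g)c_x(v)$. So $c$ is a compatible system, and Theorem \ref{homogeneity} applies.
\end{proof}

\subsection{Orbital integrals are combinations of characters}
To single out one form geometrically, we use the following result. It combines the relative Abhyankar lemma and relative purity with the comparison of Henselian and formal Laurent series (see \cite[Sections 2 and 3]{BC}).

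\begin{fact}\label{tame}
Let $R$ be a $k$-algebra, and let $\mu$ be a tamely ramified finite \'etale $F$-group of order prime to $p$.
\begin{enumerate}[(i)]
\item If $\mathcal T$ is a $\mu$-torsor over $R((z))$, then $R'\mapsto\mathcal T(R'((z)))$ is represented by a finite \'etale $R$-scheme.
\item If $\mu$ is commutative, then the \'etale sheaf associated with $R'\mapsto H^i(R'((z)),\mu)$ is the finite \'etale $k$-group $H^i(\bar k((z)),\mu)$. It vanishes for $i\geq2$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{cover}
Fix a form $\xi$. To each $w\in V^\circ(R((z)))$ one can attach a finite \'etale $R$-scheme $Y(w)$, compatibly with base change and with the action of $L(R((z)))$, with the following property. For $R=k$, the scheme $Y(w)$ has a rational point if and only if $w\in\xi$.
\end{lemma}
\begin{proof}
Choose $v\in\xi\cap V(F)$, with stabilizer $H_v\subset L_F$. Let $H^{sc}$ be the simply connected cover of the derived group of $H_v^\circ$, and let $T'$ be the connected centre of $H_v^\circ$. Choose an integer $l$, prime to $p$, that kills $H^1(F,T')$. Consider the central isogeny
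\[
\widehat H=H^{sc}\times T'\to H_v^\circ,\qquad (g,s)\mapsto gs^l,
\]
and let $\mu$ be its kernel. Since $H^1(F,H^{sc})$ is trivial \cite{BT}, an $H_v^\circ$-torsor over $F$ lifts to $\widehat H$ only if it is trivial.

The transporter $\mathcal T$ from $v$ to $w$ is an $H_v$-torsor over $R((z))$. By Fact \ref{tame}(i), the sections of $\mathcal T/H_v^\circ$ form a finite \'etale $R$-scheme. Over this scheme, $\mathcal T$ reduces to $H_v^\circ$, and the lifts of the reduction to $\widehat H$ form a $\mu$-gerbe. By Fact \ref{tame}(ii), the sheaf of isomorphism classes of lifts is a torsor under $H^1(\bar k((z)),\mu)$. Let $Y(w)$ be its total space. The construction depends only on $\mathcal T$, so it is equivariant.

For $R=k$, we have $H^2(F,\mu)\cong H^1(k,H^1(\bar k((z)),\mu))$. Hence $Y(w)$ has a rational point exactly when $\mathcal T$ has a reduction to $H_v^\circ$ that lifts to $\widehat H$. This means that $\mathcal T$ is trivial, that is, $w\in\xi$.
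\end{proof}

\begin{proposition}\label{second}
For every form $\xi$, the function $S\mapsto\langle c_x^\xi,S\rangle$ is a $\KK$-linear combination of the functions $S\mapsto\ch M(S)$, with $M$ finite and simple.
\end{proposition}
\begin{proof}
Regard $V(x)$ as a scheme. For $d\in\mathbb Z^m$, the condition $d(w)=d$ defines a locally closed affine subscheme, and involves finitely many coordinates. Lemma \ref{cover} gives an $L(x)$-equivariant finite \'etale cover of it. For a small enough lattice $V'$ and a small enough congruence subgroup $L'$, this cover descends to a finite type scheme over $V(x)/V'$ with an action of $L(x)/L'$. Let $\mathcal Y_x^d$ be the quotient stack, and let $\mathrm{ev}:\mathcal Y_x^d\to[V_x/L_x]$ be the natural map. Put
\[
N^d(S)=H_c^*\big((\mathcal Y_x^d)_{\bar k},\mathrm{ev}^*S\langle b\rangle\big),\qquad\text{where } q^b=\vol V'/\vol L'.
\]
This is independent of $V'$ and $L'$. The number $\kappa=|Y(w)(k)|$ is the same positive integer for all $w\in\xi\cap V(F)$. The trace formula for quotient stacks \cite{Beh} gives
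\begin{equation}\label{trace}
\sum_du^d\sum_j(-1)^j\operatorname{tr}\big(\mathrm{Fr},N^d(S)^j\big)=\kappa\,\langle c_x^\xi,S\rangle.
\end{equation}
For each $d$, the sum of the absolute values of all Frobenius eigenvalues converges.

By proper base change, $N^d(\Ind S)=N^d(S)$, functorially in $S$. So the space $N_C=\bigoplus_dN^d(S_C)$ does not depend on the point $x\preceq C$. Each $\cR_x$ acts on these spaces, and a given generator acts in the same way for all $x$. The group $N_L(T)(F)$ acts by transport of structure. Its subgroup $T(\cO)\subset L(C)$ acts trivially, so we obtain an action of $\Gamma$, which extends those of the groups $W_x$. An element $\gamma$ adds $\deg\gamma$ to $d$ and multiplies $\vol V'$ by $|\det_V\gamma|$. Thus conditions (a) and (b) of Proposition \ref{gluing} hold. Moreover, a generator of degree $\bq^iu^{d'}$ adds $d'$ to $d$, raises cohomological degree by $2i$, and multiplies Frobenius eigenvalues by $q^i$.

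For $\beta\in\mathbb C^\times$ and $\varepsilon\in\{0,1\}$, take the generalized $q^i\beta$-eigenspace of Frobenius in cohomological degree $2i+\varepsilon$ of $N^d$, and place it in degree $\bq^iu^d$. By Proposition \ref{gluing}, this defines a module $N_{\beta,\varepsilon}$. The left side of \eqref{trace} equals
\[
\sum_{\beta,\varepsilon}(-1)^\varepsilon\beta\,\ch N_{\beta,\varepsilon}(S).
\]
The homogeneous components of $N_{\beta,\varepsilon}$ are finite-dimensional. So its character is the sum of the characters of its simple graded subquotients, counted with multiplicity. For fixed $C$, the exponents $d$ that occur are bounded below. For fixed $C$ and $d$, the exponents $i$ are bounded above. Hence no simple subquotient is isomorphic to a nontrivial shift of itself. By Lemma \ref{simple}, all of them are finite, and their characters are monomial multiples of a finite list $\ch M_1,\dots,\ch M_s$.

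Collect the multiples of each $\ch M_j$. Evaluating at an alcove $C$ with $(M_j)_C\neq0$, we see that the coefficient is a series in $u$ with exponents bounded below, each of whose coefficients is an absolutely convergent sum. It therefore lies in $\KK$.
\end{proof}

\subsection{Proofs of Theorem \ref{local} and Corollary \ref{single}}
Part (i) of Theorem \ref{local} was established after \eqref{defH}. Part (ii) follows by evaluating Propositions \ref{first} and \ref{second} on the objects $S_\chi$ and using \eqref{theta}.

Now suppose that $e$ has a single form $\xi$. The span in Theorem \ref{local} is then a line, so $\widetilde H_1(q,t)$ is a nonzero multiple of $\Theta_\xi$. The trivial character has coefficient $1$ in $\Theta_\xi$, hence it occurs in $\widetilde H_1$. By Theorem \ref{local}(i), its coefficient there is a single monomial. Dividing $\widetilde H_1$ by this monomial, we obtain $\widetilde H_e$ with nonnegative coefficients and with $\widetilde H_e(q,t)=\Theta_\xi$.

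The constant term of \eqref{rao} comes from $\bar w\in V^\circ(k)$. The set $V^\circ(k)+\g_{>2}(k)$ is one $Q(k)$-orbit by Lang's theorem. So $\Theta_\xi$ is a power series in $t$ with constant term $\sigma(e)$, and $\widetilde H_e$ is polynomial in $t$.

Finally, \eqref{rao} converges at $u=(1,\dots,1)$, and $\xi\cap V(\cO)$ has full measure in $V(\cO)$. At this value of $u$, the coefficient of $\chi$ in $\Theta_\xi$ is therefore
\[
q^{-\dim\g_{\geq2}}\sum_iq^i\dim H_c^{2i}(V_{\bar k},S_\chi).
\]
This holds over every finite extension of $k$, so it is an identity of Laurent polynomials in $\bq$. Setting $\bq=1$ gives $\dim\chi$ by Lemma \ref{functions}(iii). \qed

\section{Counting pairs}\label{counting}
We now prove Theorem \ref{global}. Say that two pairs lie in the same \emph{class} if their generic fibres are isomorphic.

Only finitely many classes contribute to each power $t^d$. Indeed, there are finitely many possible divisors of the $f_i(\Psi)$. Remove such a divisor, together with a fixed set of points outside which $\mathcal L$ is trivial. On the remaining curve, the pair is a $Z_G(e)$-torsor. Its class is thus an element of $H^1(K,Z_G(e))=H^1(K,H)$ that is unramified outside a fixed finite set. There are finitely many possibilities for the induced $\pi_0(H)$-cover, since this group has order prime to $p$. For each cover, the class comes from a torsor under a form of $H^\circ$, which is locally trivial outside the finite set by Lang's theorem. There are finitely many such torsors by \cite{Con}.

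Fix a pair $(\cE,\Psi)$, and let $Z$ be its generic automorphism group. Let $\mathbb A\supset\widehat\cO$ be the adeles and the integral adeles of $K$. Trivialize $\cE$ and $\mathcal L$ over all completed local rings. Then $\Psi\in\g(\mathbb A)$, and its centralizer is the unimodular group $Z(\mathbb A)\subset G(\mathbb A)$. The groupoid of pairs in the class of $(\cE,\Psi)$ is
\[
Z(K)\backslash\{g\in G(\mathbb A):g^{-1}\Psi\in\g(\widehat\cO)\}/G(\widehat\cO).
\]
We compute its weighted volume by integrating over $Z(K)\backslash G(\mathbb A)$, with $\vol G(\widehat\cO)=1$. We first integrate along $Z(K)\backslash Z(\mathbb A)$.

Left multiplication by $Z(\mathbb A)$ leaves $g^{-1}\Psi$ unchanged. It changes the degree through a homomorphism $Z(\mathbb A)\to\Lambda$. Let $Z(\mathbb A)^0$ be the kernel of this homomorphism and $\Lambda_Z$ its image. The maximal split central torus of $H$ embeds in $Z$, and it surjects onto the image of $H^\circ$ in $L/[L,L]$. Since $X$ has a divisor of degree one, $\Lambda_0$ is a subgroup of finite index in $\Lambda_Z$. So the inner integral of the condition $\delta\in D$ equals
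\[
[\Lambda_Z:\Lambda_0]\,\vol\big(Z(K)\backslash Z(\mathbb A)^0\big),
\]
independently of $g$. By reduction theory (see \cite{Con}), this volume is finite exactly when the pair is elliptic.

The remaining integral over $Z(\mathbb A)\backslash G(\mathbb A)$ is a product of local orbital integrals. Its coefficient of $t^d$ is finite, because the integral elements with prescribed local values of $d$ form a compact set. A parabolic structure at $x_i$ inserts the function $\sigma(\theta\bmod z)[J_i]$ into the integral at $x_i$, and changes nothing else. By \eqref{factor}, it multiplies the contribution of the class by $\Theta_{\xi_i}[J_i]$. Summing over the elliptic classes, we obtain
\[
\Omega_e(J_1,\dots,J_n)=\sum_{\xi_1,\dots,\xi_n}\Omega_e^{\xi_1,\dots,\xi_n}\prod_{i=1}^n\Theta_{\xi_i}[J_i].
\]
Theorem \ref{global} now follows from Theorem \ref{local} and Corollary \ref{single}. \qed

\section{Special case of vector bundles}\label{gln}
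Let $G=GL_N$, and let $\lambda$ be a partition of $N$. Let $e$ have Jordan type $\lambda'$, the conjugate partition. We use the following result of Mellit \cite[Section 5]{Mel}, restated in terms of integrals.

\begin{fact}\label{mellit}
Let $\theta\in\mathfrak{gl}_N(\cO)$ be conjugate to $e$ over $F$. Choose $g$ with $g\theta g^{-1}=e$ that maps $\ker\theta\cap\cO^N$ isomorphically onto $\ker e\cap\cO^N$, and put $\deg\theta=\val\det g$. If $t^{d(\theta)}$ is replaced by $t^{\deg\theta}$ in \eqref{factor}, the Frobenius characteristic of the result is the modified Macdonald polynomial $\widetilde H_\lambda[X;q,t]$.
\end{fact}

Write $k^N=\bigoplus_{1\leq i\leq j}E_{j,i}$, where $j$ runs over the sizes of the Jordan blocks. Here $e$ kills $E_{j,1}$ and maps $E_{j,i+1}$ isomorphically onto $E_{j,i}$. Let $\eta$ act on $E_{j,i}$ by $-2i+j/(N+1)$. The resulting flag consists of the subspaces
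\[
\ker e^{i-1}+(\ker e^i\cap\operatorname{im}e^{j-i}),
\]
so it is stable under $Z_G(e)$. We have
\[
L=\prod GL(E_{j,i}),\qquad V=\bigoplus\operatorname{Hom}(E_{j,i+1},E_{j,i}),\qquad H\cong\prod_jGL(E_{j,1}).
\]
Thus $\eta$ is adapted to $e$, and $e$ has a single form. The relative invariants are the determinants $f_{j,i}$ of the components of $V$, for $i<j$.

\begin{proposition}
Under the substitution $t_{j,i}=t^{j-i}$, the Frobenius characteristic of $\widetilde H_e$ becomes $\widetilde H_\lambda[X;\bq,t]$. In particular, $\widetilde H_\lambda$ is Schur positive.
\end{proposition}
\begin{proof}
We may assume that $\theta\in w+\g_{>2}(\cO)$ with $w\in V(\cO)$. Put $K_s=\ker\theta^s\cap\cO^N$. The map
\[
\theta^{s-1}:K_s/K_{s-1}\longrightarrow K_1\cap\theta^{s-1}F^N
\]
is block triangular, and its determinant has valuation $\sum_{i<s\leq j}\val f_{j,i}(w)$. The corresponding map for $e$ is an isomorphism. The element $g$ of Fact \ref{mellit} identifies the targets of these two maps. So the determinant of $g$ on $K_s/K_{s-1}$ has the same valuation. Summing over $s$ gives
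\[
\deg\theta=\sum_{i<j}(j-i)\val f_{j,i}(w).
\]
The proposition now follows from Fact \ref{mellit} and Corollary \ref{single}, applied for infinitely many $q$.
\end{proof}

\end{document}
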